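# Localization for the fractional discrete Laplacian with Bernoulli disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $(-\Delta)^s+V$ on $\mathbb Z^d$ has pure point spectrum and no transport near the bottom of its spectrum. This holds for every $d\ge1$, every $0<s<1$, and every bounded non-constant i.i.d. potential, in particular a Bernoulli one. Local unique continuation, the usual tool for singular disorder, fails for this operator. We replace it by two quantitative unique continuation estimates that do hold on the lattice, together with a martingale inequality for resonances.

## 1. Introduction

Let $\Delta$ be the nearest-neighbour Laplacian on $\mathbb Z^d$ and let $T=(-\Delta)^s$, $0<s<1$. The off-diagonal entries of $T$ decay like $|x-y|^{-r}$, where $r=d+2s$. We study $H=T+V$. We write $|x|$ for the sup norm and $\mathbf 1_x$ for the unit mass at $x$.

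**Theorem 1.** *Let $d\ge1$ and $0<s<1$. Let $(V_x)$ be i.i.d., bounded and non-constant, and normalize the minimum of the support of their law to be $0$. There are $E_0>0$ and $C$ such that, for all $R\ge1$ and $t\in\mathbb R$,*
$$\mathbb E\sum_{|x|>R}\big|\langle \mathbf 1_x,e^{-itH}\chi_{[0,E_0)}(H)\mathbf 1_0\rangle\big|^2\le CR^{-s/120}.\tag{1.1}$$
*Almost surely the spectrum of $H$ in $[0,E_0)$ is pure point, with an orthonormal basis of eigenfunctions satisfying $\sum_x|x|^{s/200}|\psi(x)|^2<\infty$.*

The spectrum almost surely contains $[0,(4d)^s]$, so the statement is not empty. We have not optimized the exponents.

### Previous results

Bourgain and Kenig [BK] derived localization for the continuum Bernoulli model from quantitative unique continuation. For $s=1$ on $\mathbb Z^d$, Bernoulli localization is due to Carmona–Klein–Martinelli [CKM] for $d=1$. Near the spectral edge it is due to Ding–Smart [DS] for $d=2$, Li–Zhang [LZ] for $d=3$, and Li–Liu–Zhang [LLZ] for all $d\ge2$. The last three works each rest on a discrete unique continuation principle.

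For power-law hopping, the known localization theorems assume a regular single-site law [AM, S, JS, PL]. Lifshitz tails for $H$ were proved in [GR]. For Bernoulli potentials and hopping of infinite range, the best result we know is that of Liu–Shi–Zhang [LSZ]. It covers $d=1$ and rational symbols, which decay exponentially. That paper lists power-law hopping as open even for $d=1$, and long-range hopping in higher dimensions as a further open problem. Theorem 1 answers both questions for the fractional Laplacian, whose exponent $r$ can be arbitrarily close to $d$.

Our starting point is the work of Fernández-Bertolin, Roncal and Rüland [FRR]. They showed that $u$ and $Tu$ can vanish together on any finite set, and that solutions of $Hu=0$ can vanish on slabs. They also showed that qualitative unique continuation from exterior domains survives, because the symbol has a branch cut. Section 2 gives two quantitative forms of this mechanism.

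### Method

We use a multiscale analysis [FS] in which the hopping is truncated at growing scales. A resonance interacts with larger scales only through its local averages, which we call its *charge*. We measure resonances relative to their charge, and distinguish two kinds.

*Invisible* resonances have almost no charge. They must decay through many distinct orders of magnitude (Theorem 2). This is very unlikely, because each order of magnitude adds variance to a bounded supermartingale (Proposition 4).

*Visible* resonances create a field that can be detected nearby (Proposition 3). Since $r$ may be close to $d$, we need an almost Lipschitz Wegner estimate for them. We obtain it by using the free sites and Sperner argument of [BK] at many scales, combined with concentration of measure.

Successive revealing of the potential also appears, in a different form, in [LLZ]. The exponential shifts in Section 3 are borrowed from [MPX]. Notation in Sections 2 and 3 is local to those sections.

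## 2. Two unique continuation estimates

### 2.1. Solutions decay through many levels

Let $a$ be a self-adjoint operator on a Hilbert space $\mathcal H$, with $0\le a\le4d$. In this subsection $T=(a-\Delta_{\mathbb Z})^s$ acts on $\ell^2(\mathbb Z;\mathcal H)$. In the application, $-a$ is the Laplacian in the other $d-1$ variables.

**Theorem 2.** *Let $\rho\ge k\ge w\ge\log^2\rho$, with $k/w$ large in terms of $d,s,C_1$. Let $u$ be supported in $[-\rho,\rho]$, with*
$$\|u\|=1,\qquad \|Tu-g\|\le e^{-k},\qquad \|g(x)\|\le C_1\|u(x)\|.$$
*Put $F(x)=-\log\|u\|_{\ell^2([x,\infty))}$. Then there are $J\ge\exp(c\sqrt{\log(k/w)})$ integers $j_1<\dots<j_J$ with $F(j_{i+1})\ge F(j_i)+w$ and $F(j_J)\le k/4$.*

Let $P_t$ be the Poisson semigroup on $\mathbb R$. Let $\mathcal A(\beta)$ consist of the smooth real functions $\phi$ of at most logarithmic growth with $|\partial_tP_t\phi|\le\beta$ for all $t>0$. Such a function satisfies $|\phi-P_X\phi|\le\beta X$ and $|(P_X\phi)''|\le C\beta/X$. Hence on any interval of length $4X$ it is within $C\beta X$ of its chord. Put $\tau_0=\operatorname{arcosh}(1+2d)$ and $\tau_*=\tau_0+4$.

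**Lemma 2.1.** *There is $\beta_0>0$ such that no $\phi\in\mathcal A(\beta_0)$, integer $|j|\le\rho$ and $X\in[w,\beta_0k]$ satisfy both of the following.*

(a) *$|\phi'|\le\log k$ and $\phi(x)\le k/2-4\log(1+|x-j|)$ on $\mathbb R$, and $\phi$ increases on $[j-2X,j+2X]$.*

(b) *$F\ge\phi$ on $\mathbb Z$, $F(x)\ge\phi(x)+\tau_*|x-j|$ for $|x-j|\le2X$, and $F(j)\le\phi(j)+\beta_0X$.*

*Proof.* Suppose they do, and translate so that $j=0$. Constants below are independent of $\beta_0$, and powers of $\rho$ are $e^{o(X)}$.

*Step 1: $T$ acts along vertical lines.* Let $m(\zeta)=(a+2+2\cosh\zeta)^s$. The function $(a+2+2\cosh\zeta)^{s-1}$ is holomorphic for $|\operatorname{Im}\zeta|<\pi$ and decays exponentially in $|\operatorname{Re}\zeta|$. So for $|\operatorname{Im}\zeta|<3$ it equals $\int K(t)e^{it\zeta}dt$, with $\|K(t)\|\le Ce^{-3|t|}$. Define
$$\mathcal Tf(x)=\int K(t)\big[(a+2)f(x+it)+f(x+1+it)+f(x-1+it)\big]\,dt.$$
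For $f(z)=e^{\zeta z}$ this gives $m(\zeta)e^{\zeta x}$. Let $f$ be entire, of exponential type at most $2$, and in $L^2(\mathbb R)$. By the Paley–Wiener theorem, $T[(-1)^xf]=(-1)^x\mathcal Tf$. Therefore
$$\Big\|\sum_x(-1)^x\big[\mathcal Tf(x)u(x)-f(x)g(x)\big]\Big\|\le e^{-k}\|f\|_{\ell^2(\mathbb Z)}.\tag{2.1}$$

*Step 2: a test function.* Fix a smooth $\vartheta$ supported in $[-2,2]$, with $0\le\vartheta(x)\le\min(1,|x|)$ and $\vartheta\ge1/2$ for $1\le|x|\le5/4$. For a small absolute $c_1$, the function $\psi=\phi+c_1X\vartheta(\cdot/X)$ lies in $\mathcal A(1/2)$, and $\psi\le F$. The function $\Psi(x+it)=P_{|t|}\psi(x)+|t|$ is subharmonic and $(C\log k)$-Lipschitz, and
$$\psi(x)+|t|/2\le\Psi(x+it)\le\psi(x)+3|t|/2.$$

Let $l+\tau x$ be the chord of $\phi$ on $[-2X,2X]$, so $0\le\tau\le\log k$. For $|\theta|\le1/4$ put $f_0(z)=e^{l+(\tau+i\theta)z}$. Let $\chi$ be a cutoff equal to $1$ on the square $|x|,|t|\le X$ and supported in $|x|,|t|\le X+1$. If $\beta_0$ is small, then $|f_0|\le e^{\Psi-c_1X/3}$ on the support of $\nabla\chi$.

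Hörmander's theorem [H, Thm. 4.4.2] gives $v$ with $\bar\partial v=f_0\bar\partial\chi$ and
$$\int|v|^2e^{-2\Psi}(1+|z|^2)^{-2}\le\int|f_0\bar\partial\chi|^2e^{-2\Psi}.$$
The interior estimate for $\bar\partial$ on unit discs then gives $|v(z)|\le(1+|z|)^2e^{\Psi(z)-c_1X/4}$.

Apply (2.1) to the entire function $f=\chi f_0-v$. By (a) it is admissible, and the right side is at most $e^{-X}$. Since $\psi\le F$, the function $v$ contributes at most $e^{-cX}$. By (b), the terms of $\chi f_0$ with $|x|>X-2$ contribute at most $e^{-X}$. In the remaining terms, removing $\chi$ costs at most $e^{-X}$, by the decay of $K$.

Put $U(\zeta)=\sum_{|x|\le X-2}(-1)^xe^{l+\zeta x}u(x)$, and define $G$ in the same way from $g$. We have shown that
$$\|mU-G\|\le e^{-cX}\quad\text{on }\tau+i[-\tfrac14,\tfrac14].$$

*Step 3: monodromy.* By (b), $\|U\|+\|G\|\le e^{C\beta_0X}$ for $|\operatorname{Re}\zeta-\tau|\le\tau_*$. The function $m$ continues holomorphically to $\operatorname{Re}\zeta>\tau_0$. There it satisfies $m(\zeta+2\pi i)=e^{2\pi is}m(\zeta)$, and its inverse is bounded for $\operatorname{Re}\zeta\ge\tau_0+1$. Apply the two-constants theorem on the domain
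$$\tau+\big(\{|\operatorname{Re}\zeta|<\tau_*,\ |\operatorname{Im}\zeta|<1\}\cup\{\tau_0+1<\operatorname{Re}\zeta<\tau_*,\ |\operatorname{Im}\zeta|<10\}\big),$$
whose shape is fixed. It gives $\|mU-G\|\le e^{-c_2X+C\beta_0X}$ for $\operatorname{Re}\zeta=\tau+\tau_0+2$ and $|\operatorname{Im}\zeta|\le2\pi$.

Now $U$ and $G$ are $2\pi i$-periodic, while $e^{2\pi is}\ne1$. So $U$ obeys a bound of the same form on a full period. Taking Fourier coefficients gives $e^l\|u(x)\|\le e^{-c_2X+C\beta_0X}$ for $0\le x\le X-2$. Using (b) for the remaining tail, we get $F(0)\ge\phi(0)+c_2X/2$. This contradicts (b) when $\beta_0$ is small. ∎

*Proof of Theorem 2.* Put
$$n=\lfloor c\sqrt{\log(k/w)}\rfloor,\qquad \beta=\beta_0/(20n),\qquad q=\lceil8\tau_*/\beta\rceil,\qquad R=2^{q+1}.$$
Choose $c$ so that $R^{10n+2}\le k/w$. We find $2^n$ points. If $F(x+1)-F(x)\le k/R$ whenever $F(x)\le k/10$, we get $R/30\ge2^n$ points at once. So assume that $F(j_*)\le k/10$ and $F(j_*+1)>F(j_*)+k/R$ for some $j_*$.

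Call $(\phi,j)$ a *contact* if $\phi\le F$ on $\mathbb Z$ and $\phi(j)=F(j)$. Put $W=4k/\beta_0$ and $\Pi(x)=k\log(1+x^2/W^2)$, so that $\Pi\in\mathcal A(\beta_0/2)$. The Lipschitz function $e(y)=\min_x[F(x)+\Pi(x-y)]$ satisfies $e(j_*)\le F(j_*)$ and $e(j_*+W)\ge F(j_*)+k/R$. So there is $y$ with $e(y)\le k/5$ and $e'(y)\ge k/(RW)$. If $j^0$ is a minimizer for this $y$, then $\phi^0=e(y)-\Pi(\cdot-y)$ gives a contact $(\phi^0,j^0)$, and $(\phi^0)'(j^0)=e'(y)$. Since $|\Pi''|\le C/k$, we have $(\phi^0)'\ge c/R$ within distance $kR^{-4}$ of $j^0$.

For $X>0$ consider the odd function
$$\varpi_X(x)=\beta\sum_{l=1}^q2^lX\Big(\arctan\frac{x}{2^lX}-\arctan\frac{x}{R^3X}\Big).$$
Since $P_t\arctan(\cdot/b)=\arctan(\cdot/(b+t))$, it lies in $\mathcal A(5\beta)$. Moreover:

- $-R^{-2}\le\varpi_X'\le9\tau_*$ everywhere;
- $\varpi_X'\ge2\tau_*$ on $[-2X,2X]$;
- $0\le\varpi_X(x)\le\min(2RX,R^4X^2/x)$ for $x>0$.

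We build a binary tree of contacts with root $(\phi^0,j^0)$. At generation $i=1,\dots,n$ we use $X=X_i=kR^{-10i}$. Given a contact $(\phi,j)$, put $\varpi=\varpi_X(\cdot-j)$. Then
$$\mu:=\min_{\mathbb Z}(F-\phi-\varpi)\le-\beta_0X.$$
Indeed, otherwise $\tilde\phi=\phi+\varpi/2-\beta_0X$ satisfies $F-\tilde\phi\ge|\varpi|/2$, which contradicts Lemma 2.1. A minimizer $j'$ has $\varpi(j')\ge\beta_0X$, so $cX\le j'-j\le R^5X$. The two children are $(\phi,j)$ and $(\phi+\varpi+\mu,j')$.

The hypotheses of Lemma 2.1 persist along the tree. All contact points lie within $2kR^{-5}$ of $j^0$. All the functions lie in $\mathcal A(\beta_0)$, are $Cn$-Lipschitz, are at most $\phi^0+k/100$, and have slope at least $c/R$ within $kR^{-4}$ of $j^0$. Positive slope also forces the contact points into $[-\rho,\rho]$.

At descendants of the first child, $F\le F(j)+CnR^5X_{i+1}$. At descendants of the second, $F\ge\phi(j')\ge F(j)+cX_i/R$. So the $2^n$ leaves have values of $F$ that are at most $k/4$ and separated by at least $X_n/R^2\ge w$. ∎

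### 2.2. A charge is detected on a surrounding annulus

**Proposition 3.** *There are $C_2,C$ depending on $d,s$ with the following property. Let $k$ be large, $k\le\rho\le e^k$, and $|v|\le e^k$ on $\mathbb Z^d$. Suppose that $|v|+\rho^{2s}|Tv|\le b$ for $\rho<|x|\le k^{C_2}\rho$. Then*
$$\Big|\sum_{|x|\le\rho}v(x)e^{i\xi\cdot x}\Big|\le k^C\rho^db+e^{-k}\qquad\text{for }|\xi|\le k^{-C_2}/\rho .$$

*Proof.* Denote the sum by $U(\xi)$, and the same sum for $Tv$ by $U_1(\xi)$. Let $m$ be the symbol of $T$. Put $R=k^{C_2}\rho$ and $\beta=k^3/R$.

Fix a Gevrey-2 cutoff $\vartheta$ equal to $1$ on $[-1,1]^d$ and supported in $[-2,2]^d$. The kernel with symbol $\vartheta(\cdot/\beta)$ is $O(\beta^de^{-c\sqrt{\beta|x|}})$. Let $\chi$ be its convolution with the indicator of $\{|x|\le R/3\}$, and let $f=e^{i\xi\cdot x}\chi$, where $10\beta\le|\xi|\le1/\rho$.

On $f$, the operator $T$ acts by the multiplier $m\,\vartheta((\cdot-\xi)/2\beta)$, whose kernel is $O(\rho^{-2s}\beta^de^{-c\sqrt{\beta|x|}})$. So, up to errors $e^{-ck^{3/2}}$ in $\ell^1$, we have $f=e^{i\xi\cdot x}$ and $Tf=m(\xi)e^{i\xi\cdot x}$ for $|x|\le\rho$, and $f=Tf=0$ for $|x|>R$. The identity $\sum vTf=\sum fTv$ gives
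$$|m(\xi)U(\xi)-U_1(\xi)|\le CR^d\rho^{-2s}b+e^{-20k}.$$

For a Euclidean unit vector $e$, restrict to the curve $\xi_i(y)=2\arcsin(ye_i/4\rho)$, on which $m=(|y|/2\rho)^{2s}$. Along it, $U$ and $U_1$ are holomorphic and bounded by $Ce^{(d+1)k}$ for $|y|\le e^{30+d}$. Replace them by their Taylor polynomials of degree $k$. We obtain polynomials $p_1,p_2$ with $|p_1-U|\le e^{-20k}$ on $[-1,1]$ and
$$\big||y|^{2s}p_1(y)-p_2(y)\big|\le b':=CR^db+e^{-10k}\qquad\text{for }y_0:=Ck^{3-C_2}\le|y|\le1 .$$

On $y>0$, the even and odd parts of the expression inside the absolute value are sums $P=\sum c_\lambda y^\lambda$. Each has $O(k)$ nonnegative exponents, separated by $\min(2s,2-2s)$. The classical formula for the distance in $L^2(0,1)$ from $y^\lambda$ to the span of the other powers gives
$$|c_\lambda|\le\sqrt{2\lambda+1}\prod_{\lambda'\ne\lambda}\frac{\lambda+\lambda'+1}{|\lambda-\lambda'|}\,\|P\|_{L^2(0,1)}\le k^{C_3(\lambda+1)}\|P\|_{L^2(0,1)}.$$
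For the second inequality, bound each factor by $\exp((2\lambda+1)/|\lambda-\lambda'|)$.

Take $C_2=2C_3+4$. Then $\|P\|_{L^2(0,y_0)}\le\frac12\|P\|_{L^2(0,1)}$, so $\|P\|_{L^2(0,1)}\le2b'$. The coefficient bound now gives $|p_1(y)|\le k^Cb'$ for $|y|\le k^{-C_3}/2$. These pieces of curves cover the required range of $\xi$. ∎

## 3. Many levels are unlikely

Let $\Lambda$ be a set of $N$ points, with $N$ large. Let $\omega\in\{0,1\}^\Lambda$ be i.i.d. Bernoulli with a fixed parameter in $(0,1)$. Let $A_\omega=A^0+\operatorname{diag}(\lambda_x\omega_x)$, where $A^0$ is any real symmetric matrix and $C_1^{-1}\le\lambda_x\le C_1$. Let $n_t(\omega)$ count the eigenvalues of $A_\omega$ in $[-e^{-t},e^{-t}]$. Fix sets $\Lambda\supset Y_0\supset Y_1\supset\cdots$, and write $\|u\|_Y$ for the $\ell^2(Y)$ norm.

**Proposition 4.** *Let $t\ge\log N$, $m\ge1$, $w=800\,t\log N$ and $0<\delta\le e^{-4w}$. Consider the event that some real unit vector $u$ with $\|A_\omega u\|\le\delta$ satisfies*
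$$\|u\|_{Y_{j-1}}\ge\max(\delta^{1/4},e^w\|u\|_{Y_j})\tag{3.1}$$
*for at least $J$ indices $j$. Its probability is at most*
$$N\,\mathbb P(n_t>m)+2\exp\big(-cJ/(m^3\log N)\big).$$

*Proof. Step 1: two supermartingales.* Put $b=7t\log N$, $\theta_0=e^{-2t}$, $\theta_1=e^{-10b}$ and $\theta_2=e^{-100b}$. For $a=1,2$ define
$$\Phi_j(\theta)=\log|\det(A_\omega-i\delta-i\theta1_{Y_j})|,\qquad k^a_j=\frac{\Phi_j(\theta_0)-\Phi_j(\theta_a)}{\log(\theta_0/\theta_a)}.$$
By the Poisson formula, $k_j^a$ is the average, over a centred Cauchy variable $E$ of width $\delta$, of
$$\sum_\mu\frac{\log(1+\theta_0^2\mu^2)-\log(1+\theta_a^2\mu^2)}{2\log(\theta_0/\theta_a)}.$$
Here $\mu$ runs over the singular values of $1_{Y_j}(A_\omega-E)^{-1}1_{Y_j}$. The summand increases with $\mu$, so $0\le k_j^a\le k_{j-1}^a$. Comparison with $Y=\Lambda$, where the determinant factors over eigenvalues, gives $k_j^a\le n_t+1$.

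Let $\mathcal F_j$ be generated by $\omega$ outside $Y_j$. Put $f^a_j=\mathbb E[k^a_j|\mathcal F_j]$ and $g_j^a=\mathbb E[k^a_{j-1}|\mathcal F_j]$. Then $f_j^a\le g_j^a$ and $\mathbb E[g_j^a|\mathcal F_{j-1}]=f^a_{j-1}$.

Call time $j$ *tame* if $\mathbb P(n_t>m|\mathcal F_j)\le1/N$. At a tame time $f_j^a\le m+3$. By Doob's inequality, all times are tame except with probability $N\mathbb P(n_t>m)$.

Let $\mathcal D_j$ be the event that $|g_j^a-f^a_{j-1}|\ge1/4$ for some $a$. By concavity, $\sum_a(1-e^{-f_j^a/m})$ is a supermartingale with values in $[0,2]$. If $j-1$ is tame, its expected decrease at step $j$ is at least
$$cm^{-2}\,\mathbb P(\mathcal D_j|\mathcal F_{j-1}).\tag{3.2}$$

*Step 2: the effect of a flip.* Fix $j$, and put $Y=Y_{j-1}$ and $P=Y\setminus Y_j$. Given $\omega$ outside $Y_j$, call a real vector $u$ an *$h$-witness* if $\|u\|_P=1$ and, for every completion of $\omega$, the four numbers
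$$\|u\|_{Y_j},\quad\|A_\omega u\|_Y,\quad\delta^{-1/2}\|A_\omega u\|_{Y^c},\quad\delta^{1/2}\|u\|$$
are at most $h$. Let $\mathcal W_j\in\mathcal F_j$ be the event that $j$ is tame and a $\theta_2$-witness exists. A vector as in (3.1) is a multiple of a $\theta_2$-witness.

Write $\omega^x$ for $\omega$ flipped at $x$. We claim that
$$u\text{ a }\theta_a\text{-witness},\quad x\in P,\quad|u(x)|\ge\theta_a^{1/5}\quad\Longrightarrow\quad g_j^a(\omega^x)\le g_j^a(\omega)-\tfrac12.\tag{3.3}$$
For $\theta\in\{\theta_0,\theta_a\}$ put $W=\delta+\theta1_Y$ and $G=(A_\omega-iW)^{-1}$. Then $|G_{xx}|\le1/\theta$ and $\operatorname{Im}G_{xx}=\|W^{1/2}G\mathbf 1_x\|^2$. From $u=G(A_\omega-iW)u$ we get
$$|u(x)|^2\le\operatorname{Im}G_{xx}\,\big(\|W^{-1/2}A_\omega u\|+\|W^{1/2}u\|\big)^2\le C\theta\operatorname{Im}G_{xx}.$$
The flip multiplies the determinant by $1\pm\lambda_xG_{xx}$, whose modulus therefore lies between $c|u(x)|^2/\theta$ and $C/\theta$. So, for every completion, $k^a_{j-1}$ drops by at least
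$$1-\frac{C-2\log|u(x)|}{\log(\theta_0/\theta_a)}\ge\frac12 .$$
This proves (3.3).

*Step 3: switching.* We show that
$$\mathbb P(\mathcal W_j|\mathcal F_{j-1})\le Cm\log N\;\mathbb P(\mathcal D_j|\mathcal F_{j-1}).\tag{3.4}$$
Condition on $\mathcal F_{j-1}$, so that configurations are points of $\{0,1\}^P$. Choose a $\theta_2$-witness for each configuration in $\mathcal W_j\setminus\mathcal D_j$.

Let $(\xi_x)_{x\in P}$ be independent exponential variables of mean $3t$. Call $x$ the *leader* of $u$ if $|u(y)|e^{\xi_y}\le e^{-3t}|u(x)|e^{\xi_x}$ for all other $y\in P$. By lack of memory, the probability that $x$ is the leader is at least $e^{-1}$ times the probability that it maximizes $|u|e^\xi$. So a leader exists with probability at least $e^{-1}$.

We can therefore fix $\xi$, with $\max\xi\le6t\log N$, so that the set $\mathcal W'$ of configurations whose witness has a leader carries a third of the mass of $\mathcal W_j\setminus\mathcal D_j$. A leader satisfies $|u(x)|\ge e^{-b}$.

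Send $\omega\in\mathcal W'$, with leader $x$, to $\omega'=\omega^x$. By (3.3), $\omega'\in\mathcal D_j$. A flip changes probabilities by a bounded factor. So the configurations that are the only preimage of their image have total mass at most $C\mathbb P(\mathcal D_j)$.

For any other $\omega$, choose a second preimage $(\omega')^y$ of $\omega'$, and send $\omega$ instead to $\omega''=\omega^y$. Let $u_x$ and $u_y$ be the witnesses of the two preimages. We check that $\omega''\in\mathcal D_j$.

- If $|u_y(x)|\ge e^{-20b}$, apply (3.3) with $a=2$ to the flip of $x$ that takes $(\omega')^y$ to $\omega''$.
- Otherwise $u_y$ is a $\theta_1$-witness for $\omega''$. Apply (3.3) with $a=1$ to the flip of $y$ that takes $\omega''$ to $\omega$.

In both cases the other configuration is outside $\mathcal D_j$, so $\omega''\in\mathcal D_j$.

It remains to count the preimages of $\omega''$. Symmetry of $A_{\omega'}$ gives
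$$\big|\,\lambda_x|u_x(x)u_y(x)|-\lambda_y|u_y(y)u_x(y)|\,\big|\le6\theta_2 .$$
By the definition of a leader, the product of $|u_y(x)/u_y(y)|$ and $|u_x(y)/u_x(x)|$ is at most $e^{-6t}$. Hence both ratios are at most $Ce^{-3t}$. So $v_y=u_y/u_y(y)$ has leader $y$ and satisfies $\|A_{\omega''}v_y\|\le Ce^{-3t}$ for every completion.

Let $Z$ be the set of $y$ that arise in this way for a given $\omega''$. The matrix $(v_y(z))_{z,y\in Z}$ is diagonally conjugate to a matrix with unit diagonal and other entries at most $N^{-3}$. So its determinant has modulus at least $1/2$. Its singular values are at most $e^b$. If $q$ of them exceed $e^{-t}$, it follows that $|Z|\le1+q(1+b/t)$.

These $q$ singular directions give a $q$-dimensional space of combinations $v$ of the $v_y$ with $\|A_{\omega''}v\|\le C\sqrt Ne^{-2t}\|v\|\le e^{-t}\|v\|$. Since $\omega''$ is adjacent to a tame configuration, some completion of it has $n_t\le m+1$. Thus $q\le m+1$ and $|Z|\le Cm\log N$. This proves (3.4).

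*Step 4.* Count the $j$ for which $j-1$ is tame and $\mathcal W_j$ occurs. By (3.2) and (3.4), the count after any stopping time has conditional mean at most $M=Cm^3\log N$. By Markov's inequality and iteration, the count reaches $i\lceil2M\rceil$ with probability at most $2^{-i}$. ∎

## 4. Good cubes

### 4.1. Setup

**Disorder.** By [AGKW, Thm. 2.1] we may write $V_x=a(U_x)+\lambda(U_x)\omega_x$. Here the $U_x$ are uniform, the $\omega_x$ are Bernoulli with a fixed parameter in $(0,1)$, all these variables are independent, and $C_1^{-1}\le\lambda\le C_1$. Whenever we flip $\omega$, we condition on $U$.

**Parameters.** Put
$$\sigma=\frac s{10},\qquad p=\frac\sigma2,\qquad\kappa=\frac\sigma{20r},\qquad\nu=\frac{\kappa p}{100rd},\qquad\eta=\frac{\sigma\nu}{10}.$$
Then choose, in this order, $\varepsilon$ small, $\gamma$ small, $\ell_0$ large, an integer $n_1$ large, and $E_0$ small. In exponents of the form $C\varepsilon$, the constant depends only on $d,s$. Define
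$$\ell_{k+1}=\ell_k^{1+\varepsilon},\qquad L_k=\lfloor\ell_{k+1}\rfloor,\qquad\delta_k=e^{-\ell_k^\gamma},\qquad\zeta_k=e^{-\ell_k^{\varepsilon/4}}.$$
Real energies satisfy $|E|\le2E_0$.

**Truncations.** We work on discrete tori $\mathbb T$ with i.i.d. potential. Functions of $\Delta$ on $\mathbb T$ act as they do on periodic lifts to $\mathbb Z^d$ (compare the transference formula of [FRR]). Recall that $T=c_s\int_0^\infty(1-e^{t\Delta})t^{-1-s}dt$. Put
$$B_k=c_s\int_{\ell_k^2}^\infty e^{t\Delta}\frac{dt}{t^{1+s}},\quad T_k=T+B_k,\quad A_k=T_k+V-E,\quad S_k=e^{\ell_k^2\Delta/4},\quad W_k=S_k+\delta_k .$$
For $j\le k$ put $\Gamma_k=S_k^{-1}B_k$, $S_{jk}=S_j^{-1}S_k$ and $C_{jk}=S_j^{-2}(B_j-B_k)$, with $B_\infty=0$. We think of $S_ku$ as the charge of $u$, and of $\Gamma_ku$ as its field. We have
$$H-E=A_k-S_k\Gamma_k,\qquad A_j=A_k+S_jC_{jk}S_j,\qquad\Gamma_j=C_{jk}S_j+S_{jk}\Gamma_k.\tag{4.1}$$

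Say that a kernel $K$ has *mass $M$ at scale $\ell$* if $\sum|K(x)|e^{2|x|/\ell}\le CM$. For $j<k$, standard heat kernel bounds give the following at scale $\ell_k$:

- $T_k$, $S_k$ and $S_{jk}$ have mass $1$;
- $C_{jk}$ and $S_j^{-1}C_{jk}$ have mass $\ell_j^{-2s}$;
- $T_kS_{jk}$ has mass $\ell_k^{-2s}$, because $\Delta S_{jk}$ has mass $\ell_k^{-2}$.

They also give
$$0\le S_k(x),S_{jk}(x)\le C\ell_k^{-d}e^{-2|x|/\ell_k},\qquad0\le C_{jk}(x)\le C\ell_j^{-r}e^{-2|x|/\ell_k}.\tag{4.2}$$

**Cells.** In each torus of side at least $2L_k+1$, fix a maximal $L_k/8$-separated set of centres. Partition the torus into *$k$-cells* by nearest centre. The *cube* $Q$ of a cell is the ball of radius $L_k$ about its centre, itself made into a torus. Let $G_Q$ be the inverse of $A_k$ on $Q$. The cube, the cell and the points of the cell are *$k$-good* if $G_Q$ exists and

- (G1) $\|W_kG_QW_k\|<\ell_k^\sigma$;
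- (G2) $|G_Q(y,z)|<\exp(-\ell_k^{\varepsilon/2})$ whenever $|y-z|\ge L_k/10$.

Otherwise they are *bad*. Sections 5–7 prove the following.

**Theorem 5.** *For all $k$ and all $|E|\le2E_0$, a $k$-cube is bad with probability at most $\ell_k^{-p}$.*

### 4.2. Deterministic consequences of goodness

Write $[u]_{k,y}=\sup_ze^{-|z-y|/L_k}|u(z)|$ and $N_k=|S_ku|+\delta_k^2|u|$.

**Lemma 6.** *Let $A_ku=S_kg+f$, and let $y$ be $k$-good, with cube $Q$. Let $v=G_Q(S_kg+f)$, computed on $Q$ from the restrictions of $g$ and $f$. Then*
$$|u(y)-v(y)|+|S_ku(y)-S_kv(y)|\le\zeta_k\big([u]_{k,y}+[g]_{k,y}+[f]_{k,y}\big),\tag{4.3}$$
$$N_k(y)\le\ell_k^{\sigma+d\varepsilon}[g]_{k,y}+\delta_k^{-2}[f]_{k,y}+\zeta_k[u]_{k,y}.\tag{4.4}$$
*Estimate (4.3) needs only (G2) and $\|G_Q\|\le\delta_k^{-10}$, and it also holds for complex $E$.*

*Proof.* The restriction of $u$ solves the equation on the torus $Q$ up to an error $O([u]+[g])$. Within distance $4L_k/5$ of the centre, the error is smaller by a factor $e^{-L_k/5\ell_k}$. Apply $G_Q$, using (G2) for the remaining part of the error. This compares $u$ with $v$ on $B(y,L_k/4)$, and the decay of $S_k$ gives (4.3).

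The symbol of $S_k/W_k$ is at most $1$, and at most $\delta_k$ for $|\xi|>\ell_k^{\gamma-1}$. Hence
$$|S_kv(y)|+\delta_k^2|v(y)|\le\ell_k^{-d/2+d\gamma}\|W_kv\|_2 .\tag{4.5}$$
Together with (G1), this gives (4.4). ∎

**Lemma 7.** *Let $j<k$, $A_ku=S_jh+f$, and $\varpi(y)=e^{-|y-x|/\ell_k}$ for some $x$. Then*
$$\sup\varpi N_j\le\max\Big(\sup_{j\text{-bad}}\varpi N_j,\ \ell_j^{2\sigma}\sup\varpi|h|+2\delta_j^{-2}\sup\varpi|f|\Big).$$

*Proof.* Suppose the supremum is attained at a good point. Apply (4.4) there with $g=h+C_{jk}S_ju$. The terms containing $u$ are at most $(C\ell_j^{\sigma+d\varepsilon-2s}+\zeta_j\delta_j^{-2})\sup\varpi N_j$, and can be absorbed. ∎

**Lemma 8.** *Suppose a torus of side $2L_k+1$ has at most $\log^2L_k$ bad $(k-1)$-cells, and $G=A_k^{-1}$ exists. Then $|G(y,z)|\le(1+\|G\|)^2\exp(-\ell_k^{2\varepsilon/3})$ for $|y-z|\ge L_k/10$.*

*Proof.* Put $D=cL_k/\log^2L_k$. There is $\rho\in[L_k/40,L_k/20]$ such that all $x$ with $||x-z|-\rho|\le2D$ are $(k-1)$-good. By Lemma 7, $u=G\mathbf 1_z$ is at most $C\delta_k^{-4}(1+\|G\|)e^{-D/\ell_k}$ where $||x-z|-\rho|\le D$. Let $\chi$ be the indicator of $\{|x-z|>\rho\}$. Then $A_k\chi u=[T_k,\chi]u$ obeys the same bound everywhere. Apply $G$. ∎

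**Lemma 9.** *Let $u\neq0$ on a torus of side at least $2L_n+1$. Let $x_n=x_{n+1}$ maximize $N_n$. For $j<n$, let $x_j$ maximize $e^{-|y-x_{j+1}|/L_{j+1}}N_j(y)$. Put $\alpha_j=N_j(x_j)$. Then $\alpha_j\ge c\alpha_{j+1}$ and $|x_j-x_{j+1}|\le L_{j+2}$ for $j<n$, and for $j\le n$,*
$$N_j(y)+\ell_j^{2s}|\Gamma_ju(y)|\le C\alpha_j\exp\big(\min(|y-x_j|,|y-x_{j+1}|)/L_{j+1}\big).\tag{4.6}$$

*Proof.* The case $j=n$ is clear. For $j<n$, let $\mu_j$ be the maximum that defines $x_j$. Since $S_{j+1}=S_{j,j+1}S_j$, we have $\alpha_j\ge\mu_j\ge c\alpha_{j+1}$.

By (4.1) and induction, the left side of (4.6) is at most $C\mu_je^{|y-x_{j+1}|/L_{j+1}}$, which implies (4.6). The constant does not grow, because the inherited term carries a factor $\ell_j^{-2s\varepsilon}$.

Finally, (4.6) at level $j+1$ gives $N_j(y)\le C\delta_{j+1}^{-2}\alpha_{j+1}e^{|y-x_{j+1}|/L_{j+2}}$. So $|x_j-x_{j+1}|\le C\ell_{j+1}^\gamma L_{j+1}\le L_{j+2}$. ∎

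Call $x$ *$m$-perfect* if, for every $l<m$, all points of $B(x,L_{l+1})$ are $l$-good.

**Lemma 10.** *There is $C_0=C_0(\ell_0)$ with the following property. Let $1\le m\le j-3$. Suppose $x$ is $m$-perfect and all points of $B(x,L_j)$ are $m$-good.*

(a) *Let $A_ju=S_mh+f$ with $u,h,f$ real, and let*
$$b\ge\sup_{B(x,L_j)}|h|+\delta_m^{-3}\|f\|_\infty+\zeta_j(\|u\|_\infty+\|h\|_\infty).$$
*Then $|u(x)|\le C_0b$. If also $|h-b/3|\le b/1000$ on $B(x,L_{m+1})$, then $u(x)\ge b/C_0$.*

(b) *There is a real $v_x$ with $\|S_mv_x\|_1\le2C_0$, $\|v_x\|_1\le C_0\delta_m^{-3}$ and*
$$\|A_jv_x-\mathbf 1_x\|_1+\|S_mv_x\|_{\ell^1(B(x,L_j)^c)}\le2C_0\zeta_j.$$

*Proof.* (a) Take $b=1$. Put $g_m=h+C_{mj}S_mu$, and $g_l=S_{l,l+1}g_{l+1}+C_{l,l+1}S_lu$ for $l<m$. Then $A_lu=S_lg_l+f$. Lemma 7 gives $N_m(y)\le C\ell_m^{2\sigma}e^{|y-x|/\ell_j}$, so $[g_m-h]_{m,x}\le\ell_m^{-s}$.

We show by downward induction that $[g_l]_{l,x}\le3$ and $[N_l]_{l,x}\le C\ell_l^{2\sigma}$. Outside $B(x,L_{l+1})$, the bound at level $l+1$ gives $e^{-|y-x|/L_l}N_l(y)\le1$. Inside this ball we use (4.4) and absorb as in Lemma 7. This bounds $[N_l]_{l,x}$. Since $S_{l,l+1}$ is a probability kernel, it follows that for any constant $\bar g$,
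$$[g_l-\bar g]_{l,x}\le(1+C\ell_l^{-\varepsilon})[g_{l+1}-\bar g]_{l+1,x}+\ell_l^{-s}.$$
For large $\ell_0$, iterating this with $\bar g=0$ closes the induction. Under the additional hypothesis it also gives $[g_0-1/3]_{0,x}\le1/100$. Then $g_0\ge1/4$ on the $0$-cube $Q$ of $x$.

For small $E_0$, the matrix $A_0$ has nonpositive off-diagonal entries and row sums in $[c\ell_0^{-2s},C]$. So $G_Q$ and $G_QS_0$ have nonnegative entries and row sums in $[1/C,C\ell_0^{2s}]$. Both claims now follow from (4.3) at level $0$.

(b) By (a) and the Hahn–Banach theorem, for all $u,h$ we have
$$u(x)=\langle a_1,h\rangle+\langle v_x,A_ju-S_mh\rangle+\langle a_2,u\rangle+\langle a_3,h\rangle.$$
Here $a_1$ is supported in $B(x,L_j)$, and the $\ell^1$ norms of $a_1,v_x,a_2,a_3$ are at most $C_0$ times $1,\delta_m^{-3},\zeta_j,\zeta_j$ respectively. Thus $S_mv_x=a_1+a_3$ and $A_jv_x=\mathbf 1_x-a_2$. ∎

## 5. Invisible resonances

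In Sections 5 and 6, let $n>n_1$, and assume Theorem 5 at all levels below $n$. Put $L=L_n$ and $\delta=\delta_n$. Let $\mathbb T$ have side $2L+1$, and fix $E$. Each cube meets boundedly many others of its level. So, for $j<n$,
$$\text{a family of at most }\ell_j^{p/2}\ j\text{-cells contains }K\text{ bad ones with probability}\le e^{-cK}.\tag{5.1}$$

If (G1) fails on $\mathbb T$, there is a real $u\ne0$ with
$$A_nu=\beta W_n^2u,\qquad|\beta|\le\ell_n^{-\sigma}.\tag{5.2}$$
Call this resonance *invisible* if $\|S_nu\|_2\le\delta\|u\|_2$, and *visible* otherwise.

**Proposition 11.** *An invisible resonance exists with probability at most $L^{-1}$.*

*Proof.* Let $\Omega$ be the event that, for each $j<n$, every ball of radius $2L_{j+2}$ meets at most $\log^2L$ bad $j$-cells. By (5.1), $\mathbb P(\Omega^c)\le L^{-10d}$.

*Step 1: few eigenvalues are close to $E$.* Put $t=10\ell_{n-1}^\gamma$. Let $\|u\|_2=1$ and $\|(H-E)u\|_2\le e^{-t}$. Apply Lemma 9, starting at level $n-1$. Then $\alpha_j\ge c^n\delta_{n-1}^2|\mathbb T|^{-1/2}\ge\delta_{n-1}^3$ for every $j$. Each $x_j$ is $j$-bad, since otherwise (4.4) with $g=\Gamma_ju$, together with (4.6), would give $\alpha_j<\alpha_j$.

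On $\Omega$, the point $x_0$ therefore lies in one of at most $(\log^2L)^n$ cells of level $0$, and these cells do not depend on $u$. By (4.6) and the decay of $S_0$, the function $u$ cannot vanish on $B(x_0,L_2)$. Counting dimensions, and using $n\le C\varepsilon^{-1}\log\log L$, we find that on $\Omega$ the matrix $H-E$ has
$$n_t\le(CL_2)^d(\log L)^{2n}\le m:=\exp((\log\log L)^3).$$

*Step 2: cutting the torus.* Let $u$ be an invisible resonance of norm $1$, so that $\|A_nu\|_2\le\delta$. Put $D=cL/\log^2L$. On $\Omega$ there is a hyperplane $\{x_1=a\}$ whose $2D$-neighbourhood is $(n-1)$-good. Lemma 7 gives $|u|\le\delta^{0.9}$ on its $D$-neighbourhood. Set $u$ to zero there and normalize, obtaining $u'$.

Cut $\mathbb T$ along the hyperplane, and regard $u'$ also as a compactly supported function on the cylinder $\mathbb Z\times(\mathbb Z/(2L+1))^{d-1}$. The kernels of $T_n$ and $S_n$ decay at scale $\ell_n$. Hence $\|A_nu'\|_2+\|S_nu'\|_2\le\delta^{0.8}$ on both the torus and the cylinder. By (4.1), on both spaces,
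$$\|(H-E)u'\|_2\le e^{-k_*},\qquad k_*=\ell_n^\gamma/2 .$$

*Step 3: many levels.* Put $w=800t\log|\mathbb T|$. Apply Theorem 2 on the cylinder, with parameters $k_*$ and $4w\log L$ in place of $k$ and $w$. Their ratio is at least $L^c$. We obtain $\exp(c\sqrt{\log L})$ disjoint intervals, across each of which $F$ increases by at least $4w\log L$ while staying at most $k_*/4$.

Each of these intervals is a union of at most $4\log L$ dyadic intervals, so $F$ increases by at least $w$ across one of them. Some dyadic length $2^l$ occurs at least $J=\exp(c'\sqrt{\log L})$ times. Thus (3.1) holds $J$ times, with $e^{-k_*}$ in place of $\delta$, for the sets $Y_j=\{x:\ j2^l\le x_1-a\le2L\}$.

There are $O(L\log L)$ choices of $(a,l)$, and $J/m^3$ exceeds every power of $\log L$. Proposition 4 and a union bound finish the proof. ∎

## 6. Visible resonances

**Proposition 12.** *A visible resonance exists with probability at most $L^{-2\sigma/3}$.*

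Write $X\preceq Y$ for $X\le L^{C\varepsilon}Y$. We use this relation a number of times that is bounded in terms of $d,s$. So the accumulated loss is smaller than any fixed power of $L$ that occurs.

Put $R_i=L^{1-i\nu}$ for $0\le i\le I$, where $I$ is the first index with $R_I\le L^\kappa$. Let $k_0=n$. For $i\ge1$, let $k_i$ be the largest level with $\ell_{k_i}\le R_i$. Put
$$\theta_i=\max(L^{-d-\sigma},L^{-\eta}R_i^{-2r})\le R_i^{-d-\sigma},\qquad\Lambda=L^{3\gamma}.$$

All functions and weights below are bounded by $e^\Lambda$. We apply the lemmas of Section 4 at levels $l$ with $L^{\kappa/2}\le\ell_l\le L^{1-\nu}$. At these levels $\zeta_l\le e^{-\Lambda^2}$ and $\delta_l^{-3}\delta\le\delta^{1/2}$. Consequently the $\zeta$-terms, the $f$-terms, and the tails beyond distance $L_l$ of kernels of scale $\ell_l$ are smaller than every power of $L$. We omit them.

### 6.1. Chains

A *chain* $\mathbf x=(x_0,\dots,x_i)$ consists of centres $x_l$ of $k_l$-cells with $|x_{l+1}-x_l|\le L^{2\gamma}L_{k_l}$. The number of chains is $\preceq L^d$. Define
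$$\varpi_{l+1}(y)=\exp\frac{|x_{l+1}-x_l|-|y-x_l|}{L_{k_l}},\qquad\|u\|_{\mathbf x}=\max\Big(L^{d/2}\|W_nu\|_2,\ \max_{1\le l\le i}\sum\varpi_l|S_{k_l}u|\Big).$$
Let $\|\cdot\|^*_{\mathbf x}$ be the dual norm. Let $\mathcal E(\mathbf x)$ be the event that some real $u$ satisfies
$$\|u\|_{\mathbf x}=1,\qquad\|(H-E)u\|_{\mathbf x}^*\preceq\theta_i,\qquad\max_{\text{cell of }x_i}|S_{k_i}u|\succeq R_i^{-d}.\tag{6.1}$$
The implied constants depend on $i$ and are fixed successively by the proof. By (5.2) and (4.1), a visible resonance gives $\mathcal E(x_0)$ for some $x_0$.

Let $\pi_i=\sum\mathbb P(\mathcal E(\mathbf x))$, summed over chains $(x_0,\dots,x_i)$. Call $i<I$ *active* if $\theta_i=L^{-\eta}R_i^{-2r}$. Put $q=\lceil L^{4r\nu-2\eta}\rceil$. We will prove
$$\pi_i\preceq\pi_{i+1}+L^{-2}\quad(i<I),\qquad\qquad\pi_i\preceq q^{-1/2}\pi_{i+1}+L^{-2}\quad(i\text{ active}).\tag{6.2}$$

This suffices. The number $I_1\le1/\nu$ of active indices satisfies $2r\nu I_1\ge d+\sigma-\eta-2r\kappa-2r\nu$. So $q^{I_1/2}\ge L^{d+3\sigma/4}$. Since $\pi_I\preceq L^d$, (6.2) gives $\pi_0\preceq L^{-3\sigma/4}$, which proves Proposition 12.

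Fix $\mathbf x$, and write $k=k_i$, $k'=k_{i+1}$, $R=R_i$ and $\mathcal B=B(x_i,L_{k+1})$. On $\mathcal B$, the weights $\varpi_1,\dots,\varpi_i$ lie in $[1/e,e]$. By (4.1),
$$\Gamma_k=\sum_{l=0}^iS_{kk_l}C_{k_lk_{l-1}}S_{k_l},\qquad k_{-1}=\infty.$$
So (4.2) gives $|\Gamma_kv|\preceq R^{-r}\|v\|_{\mathbf x}$ on $\mathcal B$, for every $v$.

Let $u$ satisfy (6.1). The dual ball of a maximum of norms is the convex hull of their dual balls. Hence $(H-E)u=W_nh_0+\sum_{l\ge1}S_{k_l}h_l$, with $\|h_0\|_2\preceq\theta_iL^{d/2}$ and $|h_l|\preceq\theta_i\varpi_l$. It follows that
$$(H-E)u=S_kh_*+f,\qquad|h_*|\preceq\theta_i\text{ on }\mathcal B,\qquad\|f\|_\infty\preceq L^{d/2}\delta .\tag{6.3}$$

### 6.2. Passing to a smaller scale

Put $\varpi(y)=e^{-|y-x_i|/L_k}$, $Z(v)=\sum\varpi|S_{k'}v|$ and $Z=Z(u)$. Since $S_k=S_{k'k}S_{k'}$, (6.1) and (4.2) give $Z\succeq1$. Points outside $\mathcal B'=B(x_i,L^{2\gamma}L_k/2)$ contribute a negligible amount to $Z$, because $\|u\|_2\le\delta^{-1}$.

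We have $A_{k'}u=S_{k'}g+f$, with $g=C_{k'k}S_{k'}u+S_{k'k}(\Gamma_ku+h_*)$. At a $k'$-good point $y\in\mathcal B'$, (4.4) gives
$$|S_{k'}u(y)|\preceq R_{i+1}^\sigma\big([C_{k'k}S_{k'}u]_{k',y}+R^{-d-\sigma}\big).$$
By (4.2), $\sum_y\varpi(y)[S_{k'}v]_{k',y}\preceq\sum\varpi|v|$ for every $v$. Apply this to $v=S_{k'}^{-1}C_{k'k}S_{k'}u$. The contribution of the good points to $Z$ is then
$$\preceq R_{i+1}^{\sigma-2s}Z+L^{-\nu\sigma}=o(Z).$$

By (5.1), except with probability $L^{-d-2}$, at most $\log^2L$ bad $k'$-cells meet $\mathcal B'$. One of them then contributes $\succeq Z$. Let $x_{i+1}$ be its centre, and let $\mathbf x'=(\mathbf x,x_{i+1})$. Then
$$\|u\|_{\mathbf x'}=\max\big(1,Z/\varpi(x_{i+1})\big)\preceq R_{i+1}^d\max_{\text{cell of }x_{i+1}}|S_{k'}u|.\tag{6.4}$$
Also $\|\cdot\|^*_{\mathbf x'}\le\|\cdot\|^*_{\mathbf x}$ and $\theta_i\le\theta_{i+1}$. So $\mathcal E(\mathbf x')$ occurs. This proves the first part of (6.2).

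### 6.3. Free sites at which $u$ has one sign

Now let $i$ be active. Put $j=k-2$, and let $m$ be the largest level with $\ell_m\le RL^{-5r\nu}$. Thus $m<k'<j$. From $\Gamma_j=C_{jk}S_{k'j}S_{k'}+S_{jk}\Gamma_k$ we get, for every $v$,
$$|\Gamma_jv|\preceq R^{-r}\big(Z(v)+\|v\|_{\mathbf x}\big)\quad\text{on }B(x_i,10L_k).\tag{6.5}$$

Fix an $\ell_j\Lambda^{-3}$-net $\mathcal Y$ of $B(x_i,5L_k)$, with $|\mathcal Y|\preceq1$. For each $y\in\mathcal Y$, fix a set $\mathcal G_y\subset B(y,\ell_j\Lambda^{-3})$ of $2q$ points at mutual distances at least $10L_m$. Call $x\in\mathcal G_y$ *free* if it is $m$-perfect for both values of $\omega_x$. Call $y$ *usable* if

- at least $q$ points of $\mathcal G_y$ are free, and
- all points of $B(y,2L_j)$ are $m$-good for all values of $\omega$ on $\mathcal G_y$.

Neither notion depends on the values of $\omega$ on $\mathcal G_y$.

The points of $\mathcal G_y$ are free independently, each with probability at least $1-C\sum_l\ell_l^{C\varepsilon-p}\ge3/4$. Each $m$-cube contains at most one of them, and the number of $m$-cells meeting $B(y,2L_j)$ is $\preceq L^{5r\nu d}$. So $y$ is unusable with probability at most $L^{-\kappa p/4}$.

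Usability depends only on the disorder in $B(y,3L_j)$. Hence there is $K=K(d,s)$ such that, except with probability $L^{-d-2}$, the unusable points are covered by $K$ balls of radius $10L_j$. Assume this, and call the centres of these balls *obstacles*.

Start with $\rho=\Lambda^2L_j$. Whenever two obstacles are within $10\Lambda^{C_2}\rho$ of each other, delete one and multiply $\rho$ by $200\Lambda^{C_2}$. This happens at most $K$ times. At the end the obstacles are $10\Lambda^{C_2}\rho$-separated, and every unusable point is within $\rho/10$ of one of them. By the choice of $\gamma$, we have $\rho\le\ell_k\Lambda^{-C_2-1}$.

By (6.3),
$$A_ju=S_mh+f,\qquad h=S_{mj}(\Gamma_ju+S_{jk}h_*).$$
Let $M$ be the maximum of $|h|$ over the points of $B(x_i,3L_k)$ at distance at least $\rho/2$ from the obstacles.

**Claim.** $M\succeq R^{-r}$.

By Lemma 7, $|S_mu|\le R^{2\sigma}M$ at the points of $B(x_i,2.9L_k)$ at distance at least $0.6\rho$ from the obstacles. Put $v=S_ju=S_{mj}S_mu$. Then
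$$Tv=T_jS_{mj}S_mu-S_j(S_mh-S_kh_*).$$
So, on $B(x_i,2.8L_k)$ and outside the $\rho$-balls about the obstacles,
$$|v|+\rho^{2s}|Tv|\preceq R^{2s}(M+\theta_i).$$

Now evaluate $S_ku=S_{jk}v$ in the cell of $x_i$. The part of $v$ outside the $\rho$-balls contributes $\preceq R^{2s}(M+\theta_i)$. Balls about obstacles outside $B(x_i,2L_k)$ contribute negligibly. For each other ball we write its contribution as a Fourier integral. The symbol of $S_{jk}$ is at most $e^{-c\Lambda^2}$ for $|\xi|>\Lambda/\ell_k$. For smaller $\xi$, Proposition 3 applies, with $\Lambda$ in place of $k$. So this ball also contributes $\preceq R^{2s}(M+\theta_i)$.

By (6.1), $R^{-d}\preceq R^{2s}(M+\theta_i)$. Since $\theta_i\le R^{-2r}$, the claim follows.

Start at a point where $M$ is attained. As long as possible, move by at most $3L_j$ to a point where $|h|$ is more than twice as large. This stops within $2\Lambda$ steps, at a point $y_*$ whose distance from the obstacles is at least $\rho/4$. The nearest $y\in\mathcal Y$ is therefore usable. Moreover $|h|\le2|h(y_*)|$ on $B(y_*,3L_j)$.

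Up to a negligible error, $h$ equals its convolution with the kernel of symbol $\vartheta(\ell_j\xi/\Lambda)$, where $\vartheta$ is the Gevrey cutoff from Proposition 3. That kernel has mass at most $e^{-c\Lambda^{3/2}}$ beyond distance $\Lambda^2\ell_j$, and its gradient has mass $O(\Lambda/\ell_j)$. Hence $h=h(y_*)(1+O(\Lambda^{-1}))$ on $B(y_*,\ell_j\Lambda^{-2})$.

Change the sign of $u$ if necessary so that $h(y_*)>0$. Apply Lemma 10(a) with $b=3h(y_*)$, and bound $h(y_*)$ from above by (6.5). We obtain
$$R^{-r}\preceq u(x)\preceq R^{-r}Z\qquad\text{for all free }x\in\mathcal G_y .\tag{6.6}$$

### 6.4. Sperner's lemma and concentration

Let $\mathcal S(\mathbf x',y)$ be the event that $y$ is usable and some $u$ satisfies (6.1), (6.4) and (6.6). Up to probability $2L^{-d-2}$, these events cover $\mathcal E(\mathbf x)$. It remains to show that
$$\mathbb P(\mathcal S(\mathbf x',y))\le Cq^{-1/2}\,\mathbb P(\mathcal E(\mathbf x'))+L^{-d-2}.\tag{6.7}$$
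Summing (6.7) over $\mathbf x'$ and $y$ gives the second part of (6.2).

Condition on everything except the values of $\omega$ at the free points of $\mathcal G_y$, and assume $y$ is usable. Between $q$ and $2q$ independent Bernoulli variables remain.

*The event is an antichain.* Suppose it contains configurations $\omega<\omega'$, with operators $H,H'$ and functions $u,u'$. By (6.6) and (6.1),
$$R^{-2r}\preceq\langle(H'-H)u,u'\rangle=\langle u,(H'-E)u'\rangle-\langle(H-E)u,u'\rangle\preceq L^{-\eta}R^{-2r}.$$
This is impossible. By the LYM inequality, the conditional probability of $\mathcal S(\mathbf x',y)$ is at most $Cq^{-1/2}$.

*Its neighbourhood lies in $\mathcal E(\mathbf x')$.* Let $\omega\in\mathcal S(\mathbf x',y)$, with function $u$. Let $\omega'$ differ from $\omega$ at no more than $\sqrt q\log L$ free points. Take $v_x$ from Lemma 10(b) for the configuration $\omega'$, and put
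$$v=-\sum_x(V'_x-V_x)u(x)v_x .$$
Up to a negligible error, $(H'-E)(u+v)=(H-E)u-B_jv$.

By (6.6), $\|S_mv\|_1\preceq\sqrt qR^{-r}Z$, and $S_mv$ is negligible outside $B(y,2L_j)$. On that ball all the weights of $\mathbf x'$ are at most $C/\varpi(x_{i+1})$. Therefore
$$\|v\|_{\mathbf x'}+R_{i+1}^d\|S_{k'}v\|_\infty\preceq\sqrt qR^{-r}\|u\|_{\mathbf x'}\le L^{-\kappa/2}\|u\|_{\mathbf x'}.$$
So the inequality in (6.4) also holds for $u+v$. Moreover $\langle B_jv,w\rangle=\langle S_jv,\Gamma_jw\rangle$ for every $w$, so (6.5) gives
$$\|B_jv\|_{\mathbf x'}^*\preceq\sqrt qR^{-2r}Z\preceq\theta_{i+1}\|u\|_{\mathbf x'}.$$
Normalizing $u+v$, we conclude that $\omega'\in\mathcal E(\mathbf x')$.

Suppose the conditional probability of $\mathcal S(\mathbf x',y)$ is at least $L^{-d-2}$. By the bounded differences inequality, its Hamming neighbourhood of radius $\sqrt q\log L$ has conditional probability at least $1/2$. The same is then true of $\mathcal E(\mathbf x')$. Together with the antichain bound, this gives (6.7). Proposition 12 is proved. ∎

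## 7. Proof of Theorem 5

*Levels $k\le n_1$.* With probability at least $1-\ell_k^{-1}$, every subcube of $Q$ of side $\log^2\ell_k$ contains a site with $V\ge c$. Since $T_k\ge T\ge-c\Delta$, the Poincaré inequality gives $T_k+V\ge(\log\ell_k)^{-C}$. For $E_0$ small in terms of $n_1$, a bound of the same form holds for $A_k$. This gives (G1).

Conjugating $T_k$ by $e^{|x-z|/\ell_k}$ changes it in norm by at most
$$C\ell_k^{-1}\int_0^{\ell_k^2}\min(t,\sqrt t)\,t^{-1-s}dt\le C\ell_k^{-s}.$$
Hence $|G_Q(y,z)|\le(\log\ell_k)^Ce^{-|y-z|/\ell_k}$, which gives (G2).

*Levels $n>n_1$.* The size of $n_1$ required in Sections 5 and 6 does not depend on $E_0$, so there is no circularity. By Propositions 11 and 12, (G1) fails with probability at most $L^{-1}+L^{-2\sigma/3}$. By (5.1), there are more than $\log^2L$ bad $(n-1)$-cells with probability at most $L^{-1}$. Outside these events $\|G_Q\|\le\ell_n^\sigma\delta_n^{-2}$, and Lemma 8 gives (G2). The total probability is at most $\ell_n^{-p}$. ∎

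## 8. Proof of Theorem 1

Fix a level $k$ that is large in terms of $E_0$. Write $\ell=\ell_k$ and $\delta=\delta_k$, and let $X\preceq Y$ now mean $X\le\ell^{C\varepsilon}Y$. For a $k$-cube $Q$, let $H_Q=T_k+V$ on $Q$, and put
$$G_Q(z)=(H_Q-z)^{-1},\qquad M_Q(z)=W_kG_Q(z)W_k,$$
$$\mathcal Z=\{|\operatorname{Re}z|\le\tfrac32E_0,\ \delta^7\le\operatorname{Im}z\le\ell^{-\sigma}\}.$$
For $z\in\mathcal Z$, the Poisson measure $P_z$ gives mass at least $3/4$ to $[-2E_0,2E_0]$.

### 8.1. Complex energies

**(i)** *For fixed $z\in\mathcal Z$, $\mathbb P(\|M_Q(z)\|\ge2\ell^\sigma)\le4\ell^{-p}$.*

On this event there is a real unit vector $v$ such that $F(z)=\langle v,M_Q(z)v\rangle$ has modulus at least $\ell^\sigma$. The function $F$ is a rational Herglotz function, real on $\mathbb R$, so it maps $P_z$ to $P_{F(z)}$. Thus $P_z\{|F|\ge|F(z)|\}=1/2$. The energies in $[-2E_0,2E_0]$ at which $Q$ is bad therefore have $P_z$-measure at least $1/4$. Apply Theorem 5 and Fubini's theorem.

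**(ii)** *With probability at least $1-\ell^{-1}$, $G_Q(z)$ satisfies (G2) for all $z\in\mathcal Z$.* We then call $Q$ *regular*.

The set of bad energies of a $(k-1)$-cube is closed. It has at most $\ell^C$ boundary points, since they are roots of at most $\ell^C$ nonzero polynomials of degree at most $\ell^C$.

Suppose more than $\log^2L_k$ cells of $Q$ of level $k-1$ are bad at one energy in $[-2E_0,2E_0]$. Then $c\log^2\ell$ disjoint cubes are bad together, either at $-2E_0$ or at a boundary point belonging to one of them. By independence and Theorem 5, this has probability at most $\ell^C(\ell^{C\varepsilon-p})^{c\log^2\ell-1}\le\ell^{-1}$.

Otherwise Lemma 8 applies at almost every energy in $[-2E_0,2E_0]$. For $|y-y'|\ge L_k/10$, subharmonicity then gives
$$\log|G_Q(z)(y,y')|\le2\int\log(1+\|G_Q(E)\|)\,dP_z(E)-\tfrac34\ell^{2\varepsilon/3}.$$
The integral is $O(\ell^\gamma)$, because $P_z\{\|G_Q\|>t\}\le|Q|/(t\operatorname{Im}z)$. This proves (ii).

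**(iii)** *Let $z,z'$ lie in the upper half-plane. If $|z-z'|\le b\operatorname{Im}z'$, and $|e-z'|\le b|e-z|$ for all eigenvalues $e$ of $H_Q$, then $\|M_Q(z)\|\le(1+b^2)\|M_Q(z')\|$.*

Indeed, $|(e-z)^{-1}-(e-z')^{-1}|\le b^2\operatorname{Im}(e-z')^{-1}$.

### 8.2. Eigenfunctions on a large torus

Let $n\ge k$, and let $\mathbb T$ have side $2L_{n+1}+1$. Let $\psi$ run over the members of a real orthonormal eigenbasis of $H$ on $\mathbb T$ with eigenvalue $E\le E_0$. Attach to each $\psi$ the points $x_j$ of Lemma 9. Let $D_k(\psi)$ be the sum of $|\psi|^2$ over $B(x_{k+1},10L_{k+1})\setminus B(x_k,10L_k)$. We prove that
$$\mathbb E\sum_\psi D_k(\psi)\le|\mathbb T|\,\ell^{-p/2}.\tag{8.1}$$

For disjoint $k$-cubes $Q,Q'$ we define a space $\mathcal V(Q,Q')$ of functions supported in the cell of $Q$. If either cube is irregular, it consists of all such functions. Otherwise it is spanned by the restrictions to the cell of the following functions, where $w$ runs over powers of $2$:

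- the eigenvectors of $H_Q$ whose eigenvalue $e$ satisfies $e+iw\in\mathcal Z$ and $\|M_{Q'}(e+iw)\|\ge2\ell^\sigma$ for some $w$;
- the functions $G_Q(z)e^{i\xi\cdot x}$ with $|\xi|\le\ell^{\varepsilon-1}$, where $z=e'+iw\in\mathcal Z$, $e'$ is an eigenvalue of $H_{Q'}$, and $\|M_Q(z)\|\ge2\ell^\sigma$.

There are $\preceq1$ values of $w$ and of the torus frequency $\xi$. By independence of the two cubes, (i) and (ii),
$$\mathbb E\dim\mathcal V(Q,Q')\preceq\ell^{d-p}.\tag{8.2}$$

Fix $\psi$, and put $\alpha=\alpha_k\le C\ell^{-d/2}$ and $g=\Gamma_k\psi$. If $\alpha\le\delta^3$, then (4.6) gives $D_k(\psi)\le\delta$. So assume $\alpha>\delta^3$.

Let $Q'$ be the cube of $x_k$. Let $Q$ be the cube of any cell that meets the region defining $D_k(\psi)$. The two cubes are disjoint and lie within distance $2L_{k+2}$ of each other. We claim that
$$\text{the restriction of }\psi\text{ to the cell of }Q\text{ is within }C\ell^{-\sigma}\text{ of }\mathcal V(Q,Q')\text{ in }\ell^2.\tag{8.3}$$

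We may assume that both cubes are regular. By (4.6), $g$ has $\ell^2$ norm $\preceq\ell^{d/2-2s}\alpha$ on each of them. For every $z$,
$$(T_k+V-z)\psi=S_kg+(E-z)\psi .$$

First take $z=E+iw_0$, where $w_0=\ell^{d-5\sigma}\alpha^2$. Use (4.3) and (4.5) on $Q'$, together with $\|W_kG_{Q'}(z)\|^2\le\|M_{Q'}(z)\|/w_0$. After division by $\alpha$, they give
$$1\preceq\ell^{-2s}\|M_{Q'}(z)\|+\big(\ell^{-5\sigma}\|M_{Q'}(z)\|\big)^{1/2}.$$
Thus $\|M_{Q'}(z)\|\succeq\ell^{5\sigma}$.

Let $e'$ be the eigenvalue of $H_{Q'}$ nearest to $E$. Let $w$ be the least power of $2$ with $w\ge\max(w_0,|E-e'|)$, and put $z_1=e'+iw$. By (iii) with $b=5$, we have $\|M_{Q'}(z_1)\|\ge\ell^{4\sigma}$. In particular $w\le4\ell^{-4\sigma}$, so $z_1\in\mathcal Z$. By (4.3), on the cell of $Q$,
$$\psi=G_Q(z_1)S_kg+(E-z_1)G_Q(z_1)\psi+O(\zeta_k).$$

Expand the second term in eigenvectors of $H_Q$. Those with $|e-e'|>\ell^\sigma w$ contribute at most $2\ell^{-\sigma}$ in norm. For the others, (iii) with $b=2\ell^\sigma$ gives $\|M_{Q'}(e+iw)\|\ge2\ell^\sigma$, so their restrictions lie in $\mathcal V(Q,Q')$.

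For the first term there are two cases. If $\|M_Q(z_1)\|\ge2\ell^\sigma$, it is within $\delta^{-7}e^{-c\ell^{2\varepsilon}}$ of $\mathcal V(Q,Q')$, since $S_k$ damps the other frequencies. Otherwise its squared norm is at most $2\ell^\sigma\|g\|_Q^2/w\preceq\ell^{6\sigma-4s}$. This proves (8.3).

By (8.3), the sum of $|\psi|^2$ over the cell is at most $2\|\Pi\psi\|^2+C\ell^{-2\sigma}$, where $\Pi$ is the orthogonal projection onto $\mathcal V(Q,Q')$. Also $\sum_\psi\|\Pi\psi\|^2\le\dim\mathcal V(Q,Q')$. Each $\psi$ involves $\preceq1$ cells, and the number of possible pairs $(Q,Q')$ is $\preceq|\mathbb T|\ell^{-d}$. So (8.2) gives (8.1).

### 8.3. Conclusion

Summing (8.1) over the levels from $k$ to $n$ gives
$$\mathbb E\sum_\psi\|\psi\|^2_{B(x_k,10L_k)^c}\le C|\mathbb T|\ell_k^{-p/2}.$$
Let $\varphi$ be continuous, with $|\varphi|\le1$ and $\varphi=0$ on $[E_0,\infty)$. For any set $X\subset\mathbb T$, orthonormality gives
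$$\|1_{X^c}\varphi(H)1_X\|_{HS}^2\le2\sum_{\psi:\,x_k\in X}\|\psi\|_{X^c}^2+2\sum_{\psi:\,x_k\notin X}\|\psi\|_X^2 .$$
Sum this over all translates $X$ of $B(0,R/2)$, divide by $|\mathbb T||X|$, and use translation invariance. We get
$$\mathbb E\sum_{|x|>R}|\varphi(H)(x,0)|^2\le C\big(\ell_k^{-p/2}+L_k/R\big).$$
For large $R$, choose $k$ with $L_k\le\sqrt R<L_{k+1}$. The right side is then at most $CR^{-p/6}=CR^{-s/120}$.

As $n\to\infty$, the torus operators converge strongly to $H$ on $\mathbb Z^d$. By Fatou's lemma the bound passes to the limit. A second use of Fatou's lemma extends it to $\varphi(E)=e^{-itE}\chi_{(-\infty,E_0)}(E)$. This proves (1.1).

Let $\phi_c$ be the continuous spectral part of $\chi_{[0,E_0)}(H)\mathbf 1_0$. By Wiener's theorem, the time average of the sum in (1.1) converges to
$$\|\phi_c\|^2+\sum_{E\in[0,E_0)}\ \sum_{|x|>R}|\chi_{\{E\}}(H)\mathbf 1_0(x)|^2 .$$
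The expectation of this limit is at most $CR^{-s/120}$ for every $R$. So almost surely $\phi_c=0$, and every $\chi_{\{E\}}(H)\mathbf 1_0$ with $E<E_0$ has a finite moment of order $s/200$. The same holds for each $\mathbf 1_y$. Applying the Gram–Schmidt process in each eigenspace completes the proof of Theorem 1. ∎
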